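\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\EO}{\mathrm{EO}}
\newcommand{\LWE}{\mathrm{LWE}}
\newcommand{\wid}{\mathrm{width}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{Lattice Barriers for Exact Convex Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A convex function on $\R^n$ with a unique minimizer in $\{0,1\}^n$ can be minimized exactly with $O(n\log n)$ calls to a subgradient oracle in exponential time. The known polynomial-time algorithms use lattice basis reduction and make about $n^2$ calls. For submodular functions this gap was closed recently. We show that in general it cannot be closed, under standard hardness assumptions for lattice problems.

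Firstly, we prove that a polynomial-time algorithm making $O(n^{2-\delta})$ subgradient calls, or $O(n^{3-\delta})$ function evaluations, would solve Learning with Errors in dimension $d$ with modulus $2^{\tilde O(d^{1-\delta})}$. It would thus give a quantum algorithm for worst-case lattice problems with an approximation factor of the same order.

Secondly, we identify the source of the difficulty as the size of the coefficients. If the constraints and the kinks of the objective have integer normals bounded by $\Delta$, there are $N$ known kink directions, and the minimizers form an integral polytope in $[-R,R]^n$, then $O(n\log(nNR\Delta))$ calls suffice in polynomial time, whatever the function values are. For linear optimization over integral polytopes, our lower bound shows that the dependence on $\Delta$ is optimal.
\end{abstract}

\section{Introduction}

Let $f:\R^n\to\R$ be a convex function with a unique minimizer $x^*$, and let $R$ be a positive integer. In the \emph{integral convex minimization} problem, the task is to
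\begin{equation}\label{prob:icm}
\text{find }x^*,\text{ given that }x^*\in\Z^n\text{ and }\|x^*\|_\infty\le R. \tag{ICM}
\end{equation}
We consider two ways of accessing $f$. A \emph{first-order oracle} returns $f(x)$ and a subgradient at a rational point $x$. An \emph{evaluation oracle} receives $x$ and an integer $p$ in unary, and returns a rational number within $2^{-p}$ of $f(x)$. Cutting plane methods reach accuracy $\varepsilon$ in about $n\log(1/\varepsilon)$ first-order calls. The accuracy needed to identify $x^*$, however, depends on the function values. We are interested in bounds that do not.

The main example is submodular function minimization (SFM), where $f$ is the Lov\'asz extension and a subgradient costs $n$ evaluations, each taking time $\EO$. Gr\"otschel, Lov\'asz, and Schrijver \cite{GLS} gave the first strongly polynomial algorithm for SFM, and solved \eqref{prob:icm} by combining the ellipsoid method with lattice basis reduction \cite{LLL}. Lee, Sidford, and Wong \cite{LSW} obtained the bound $\tilde O(n^3\cdot\EO+n^4)$ for SFM. Dadush, V\'egh, and Zambelli \cite{DVZ} derived it from a black-box scheme that makes any approximate SFM algorithm exact, at the price of a factor of about $n$.

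Jiang \cite{Jiang} showed that a factor $n$ suffices for all instances of \eqref{prob:icm}. Given a $\gamma$-approximation algorithm for the shortest vector problem, his algorithm makes $O(n\log(\gamma nR))$ calls. For polynomially bounded $R$, this gives $O(n^2\log\log n/\log n)$ calls in polynomial time, and $O(n\log n)$ calls in exponential time. A faster implementation with $O(n^2\log n)$ calls appears in \cite{JLSZ}. Very recently, Ene and Nguyen \cite{EN} removed the factor $n$ for SFM, with a strongly polynomial $\tilde O(n^2\cdot\EO+n^3)$ algorithm. It remained open whether an efficient algorithm can avoid this factor in general.

\paragraph{Our contributions}
We give a negative answer, based on the hardness of \emph{Learning with Errors} (LWE); see Section~\ref{sec:prelim} for the definition. Algorithms are randomized Turing machines that succeed with probability at least $2/3$ on every instance.

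\begin{theorem}\label{thm:main}
Fix $\delta\in(0,1)$. Suppose that a polynomial-time algorithm solves \eqref{prob:icm} whenever $x^*\in\{0,1\}^n$, using either
\begin{enumerate}[(a)]
\item $O(n^{2-\delta})$ calls to a first-order oracle, or
\item $O(n^{3-\delta})$ calls to an evaluation oracle.
\end{enumerate}
Then LWE in dimension $d$ can be solved in polynomial time for a modulus $2^{\tilde O(d^{1-\delta})}$. Consequently, the problems GapSVP and SIVP can be approximated within a factor $2^{\tilde O(d^{1-\delta})}$ on all $d$-dimensional lattices in quantum polynomial time.
\end{theorem}

The best factors known in polynomial time, classical or quantum, are $2^{\Theta(d\log\log d/\log d)}$; see \cite{Peikert}. Unless this exponent can be improved polynomially, Jiang's algorithm is optimal up to a factor $n^{o(1)}$, and the result of Ene and Nguyen does not extend to general convex functions. For first-order oracles we obtain a sharper tradeoff.

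\begin{theorem}\label{thm:tradeoff}
Let $\kappa(n)$ be computable in time polynomial in $n$, with $\log n\le\kappa(n)=o(n)$. Suppose that an algorithm solves \eqref{prob:icm} for $R=n^2$ with $O(n\kappa(n))$ first-order calls in time $T(n)$. Then LWE in dimension $d$ can be solved in time $\mathrm{poly}(d,T(3d))$ for a modulus $2^{O(\kappa(3d))}$.
\end{theorem}

This is the same relation as in Jiang's upper bound: $n\log\gamma$ calls correspond to a lattice gap $\gamma^{O(1)}$. In particular, a polynomial-time algorithm with $O(n\log(nR))$ calls would break LWE with a polynomial modulus. Both theorems are conditional, and they have to be: if $\mathrm{P}=\mathrm{NP}$, then Jiang's algorithm can be run with $\gamma=1$. They give no lower bound for submodular functions.

Our second contribution is an algorithm showing that the barrier disappears when the coefficients are small. Let $B\subseteq[-R,R]^n$ be a box with integer vertices, and let $\D\subseteq\Z^n$ be finite. We call a convex function $f:B\to\R$ \emph{$\D$-linear} if it is affine on every cell
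\[
\{x\in B:\ k_a\le a^\T x\le k_a+1\ \ \forall a\in\D\},\qquad k\in\Z^\D .
\]
Its slopes are arbitrary.

\begin{theorem}\label{thm:alg}
Let $\D\subseteq\{-\Delta,\dots,\Delta\}^n$ be a given set of $N$ vectors that includes the unit vectors, and let $f:B\to\R$ be $\D$-linear and given by a first-order oracle. Let $P\subseteq B$ be a nonempty polytope, given by a separation oracle that returns inequalities $a^\T x\le b$ with $a\in\{-\Delta,\dots,\Delta\}^n$. If the minimizers of $f$ over $P$ form an integral polytope, then an integral minimizer can be found with $O(n\log(nNR\Delta))$ oracle calls and an expected number $\mathrm{poly}(N,\log(R\Delta))$ of arithmetic operations.
\end{theorem}

The normals returned by the separation oracle need not belong to $\D$, and there may be exponentially many of them. For example, any linear objective can be optimized over a $0/1$ polytope with $O(n\log n)$ separation calls and polynomially many operations, as long as the oracle returns polynomially bounded coefficients. In Section~\ref{sec:tight} we show that the term $n\log\Delta$ is necessary for polynomial-time algorithms, again assuming that LWE is hard.

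Section~\ref{sec:prelim} collects the results we use. Section~\ref{sec:first} proves the lower bounds for first-order oracles, and Section~\ref{sec:eval} treats evaluation oracles. The algorithm is in Section~\ref{sec:alg}. Section~\ref{sec:variants} discusses variants for separation oracles.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean norm, $[m]=\{1,\dots,m\}$, and $\mathbf 1$ for the all-ones vector. Floors of vectors are taken coordinatewise. The width of a set $K$ along $a$ is $\wid_a(K)=\max_{x\in K}a^\T x-\min_{x\in K}a^\T x$.

\paragraph{Learning with Errors}
Let $\chi$ be the distribution obtained by rounding a Gaussian with density proportional to $e^{-\pi x^2/(9d)}$ to the nearest integer. For $q=2^k$, the problem $\LWE(d,q)$ is to distinguish the pairs
\[
(A,\ As+e\bmod q)\qquad\text{and}\qquad(A,\ u),
\]
where $A\in\Z_q^{d\times d}$ and $u\in\Z_q^d$ are uniform, and $s,e\sim\chi^d$. We call these the \emph{planted} and the \emph{uniform} case. To solve the problem means to distinguish them with constant advantage. With probability $1-2^{-\Omega(d)}$, we have $\|s\|_\infty,\|e\|_\infty\le d$.

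Recall that GapSVP asks for the length of a shortest nonzero lattice vector, and SIVP for $d$ short linearly independent lattice vectors.

\begin{theorem}[\cite{Regev,PRS}]\label{thm:regev}
Let $\log_2d\le k\le d$. If $\LWE(d,2^k)$ can be solved in polynomial time, then GapSVP and SIVP in dimension $d$ can be approximated within $\tilde O(\sqrt d\,2^k)$ in quantum polynomial time.
\end{theorem}

The cited papers use a uniform secret and polynomially many samples. Our form follows by the transformation of \cite{ACPS}. Among $O(d)$ samples, find a block $(A_0,b_0)$ with $A_0$ invertible, and take a further block $(A_1,b_1)$ of $d$ samples. Then $A=-A_1A_0^{-1}$ and $b=b_1+Ab_0$ form an instance as above, in which $s$ and $e$ are the errors of the two blocks.

\paragraph{Probabilistic facts}
The next lemma is Hoeffding's inequality combined with a coupling to fair coins.

\begin{lemma}\label{lem:coins}
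Let $Z_1,\dots,Z_L\in\{0,1\}$ satisfy $\Pr[Z_t=1\mid Z_1,\dots,Z_{t-1}]\ge1/2$ for all $t$. Then $\Pr[\sum_tZ_t\le L/4]\le e^{-L/8}$.
\end{lemma}

We use two standard facts about a standard Gaussian vector $X$. If $\mathcal E$ is an event of probability $p$, then $\|\E[X\mid\mathcal E]\|^2\le2\ln(1/p)$; this follows from Jensen's inequality applied to $e^{v^\T X}$. If $\mathcal E$ is the event that $X$ lies in a given convex set, then $\mathrm{Cov}(X\mid\mathcal E)\preceq I$ \cite{BL}.

\paragraph{Inscribed ellipsoids}
For an ellipsoid $E$ in an affine subspace of $\R^n$, let $\mu(E)$ be the product of its semi-axes. For a convex body $K$ in that subspace, let $\mu(K)$ be the maximum of $\mu(E)$ over $E\subseteq K$. An ellipsoid $E\subseteq K$ is \emph{$\gamma$-maximal} if $\mu(E)\ge\gamma\mu(K)$.

\begin{theorem}[\cite{TKE,KT}]\label{thm:ellipsoid}
Let $E\subseteq K$ be $\gamma$-maximal, with center $z$.
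\begin{enumerate}[(i)]
\item If $H$ is a halfspace with $z$ on its boundary, then $\mu(K\cap H)\le0.845\,\gamma^{-2}\mu(K)$.
\item If $\gamma\ge0.99$, then $K\subseteq z+2n(E-z)$.
\end{enumerate}
For a polytope $K$ given by rational inequalities, the center of a $0.99$-maximal ellipsoid can be computed in polynomial time.
\end{theorem}

\section{The lower bound for first-order oracles}\label{sec:first}

We turn an LWE instance into a convex function whose minimizer contains the secret. The oracle can be simulated from the public data, except at points that nearly solve a certain linear system. The simulated answers disclose the right-hand side of this system slowly, a constant number of bits per call. If the right-hand side is uniform, then an algorithm with few calls cannot come close to solving the system. In the planted case it must do so, since it finds the minimizer.

In this section and the next, $d$ is sufficiently large, $k$ is a multiple of $3$ with $\log_2d\le k\le d$, and $q=2^k$.

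\paragraph{The linear system}
Represent an instance $(A,b)$ by integers in $\{0,\dots,q-1\}$, and let $\beta:=b/q\in[0,1)^d$. In the uniform case, the $dk$ binary digits of $\beta$ are independent fair coins, independent of $A$. In the planted case, $As+e-qr=b$ for an integer vector $r$. We ignore the negligible event that $\|(s,e)\|_\infty>d$; then $\|r\|_\infty\le2d^2$. We use two encodings.
\begin{itemize}
\item \emph{Integer encoding.} Let $n=3d$, $R=n^2$, $x^*=(s,e,r)$, and $Y(x)=\frac1q(A\mid I\mid-qI)x$.
\item \emph{Binary encoding.} Substitute $-2d^2+\sum_\ell2^\ell x_\ell$ for each of these variables, using $\lceil\log_2(4d^2+1)\rceil$ new ones. This gives $n=O(d\log d)$, $R=1$, a point $x^*\in\{0,1\}^n$, and an affine map $Y$.
\end{itemize}
In both cases $Y:\R^n\to\R^d$ depends only on $A$, and in the planted case
\begin{equation}\label{eq:planted}
Y(x^*)=\beta,\qquad\|x^*\|_\infty\le R .
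\end{equation}
The goal of this section is the following statement.

\begin{theorem}\label{thm:first}
Fix either encoding. Suppose that an algorithm $\A$ solves \eqref{prob:icm} for minimizers of that form in time $T$, with at most $dk/12$ first-order calls. Then $\LWE(d,2^k)$ can be solved in time $\mathrm{poly}(d,T)$.
\end{theorem}

\subsection{Layered functions}

Let $\varphi_0(x):=\max\{\|x\|_\infty/R,\ \|Y(x)\|_\infty\}-1$. We say that convex functions $\varphi_0,\dots,\varphi_L$ on $\R^n$ are \emph{$\Lambda$-layered}, where $\Lambda\ge5$, if
\begin{equation}\label{eq:layered}
\varphi_t\le\Lambda\max\{1,\varphi_0,\dots,\varphi_{t-1}\}\qquad\forall t\in[L].
\end{equation}
With $\omega:=1/(2\Lambda)$, define
\[
\Phi(x):=\max_{0\le t\le L}\varphi_t(x),\qquad h(x):=\max_{0\le t\le L}\omega^t\varphi_t(x).
\]
A point $x$ \emph{stops at layer $\tau$} if $\tau$ is the smallest index with $\varphi_\tau(x)\ge1$. It \emph{passes layer $t$} if $\varphi_0(x),\dots,\varphi_t(x)<1$. The simulation will use $h$. In the planted case we also define
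\begin{equation}\label{eq:f}
f(x):=\max\left\{h(x),\ \omega^{L+1}\|x-x^*\|_\infty/R\right\}.
\end{equation}

\begin{lemma}\label{lem:layered}
Let $\varphi_0,\dots,\varphi_L$ be $\Lambda$-layered.
\begin{enumerate}[(i)]
\item If $x$ stops at layer $\tau$, then $\omega^t\varphi_t(x)<\omega^\tau\varphi_\tau(x)$ for all $t>\tau$.
\item In the planted case, if $\Phi(x)\ge1/2$, then $f=h$ in a neighbourhood of $x$.
\item In the planted case, if $\Phi(x^*)\le0$, then $x^*$ is the unique minimizer of $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), note that $\varphi_\tau(x)=\max\{1,\varphi_0(x),\dots,\varphi_\tau(x)\}$. Induction on \eqref{eq:layered} gives $\varphi_t(x)\le\Lambda^{t-\tau}\varphi_\tau(x)$, and $\omega\Lambda=1/2$.

For (ii), we have $\|x-x^*\|_\infty/R\le\varphi_0(x)+2\le5\Phi(x)$. The second term in \eqref{eq:f} is therefore at most $\omega^L\Phi(x)/2$, whereas $h(x)\ge\omega^L\Phi(x)$.

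For (iii), we have $f(x^*)=0$, and $f$ is positive elsewhere.
\end{proof}

\subsection{Analysis}

We create one layer for each octal digit of $\beta$. Let $L:=dk/3$. For $j\in[k/3]$, $i\in[d]$, and $t=(j-1)d+i$, define
\begin{equation}\label{eq:digit}
\varphi_t(x):=\left|8^jY_i(x)-\fl{8^j\beta_i}\right|-1 .
\end{equation}
By \emph{digit $t$} we mean the $j$th octal digit of $\beta_i$. Thus $\varphi_t$ depends only on $A$ and on digits $1,\dots,t$. We have
\[
\left|8^jY_i(x)-\fl{8^j\beta_i}\right|\le8\left|8^{j-1}Y_i(x)-\fl{8^{j-1}\beta_i}\right|+7 .
\]
Hence $\varphi_t\le8\varphi_{t-d}+14$ if $j>1$, and $\varphi_t\le8\varphi_0+14$ if $j=1$. The sequence is therefore $22$-layered. In the planted case, \eqref{eq:planted} gives $\Phi(x^*)\le0$.

The functions $h$ and $f$ are maxima of polynomially many affine functions of polynomial encoding length. Their oracles return the value and the gradient of the first maximizing piece in a fixed order.

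\begin{proof}[Proof of Theorem~\ref{thm:first}]
Given $(A,b)$, run $\A$ with the oracle of $h$, and halt it if it exceeds its bound on time or calls. Regard its output as one last query. Accept if some query $x$ has $\Phi(x)<1$.

\smallskip\noindent\emph{Planted case.} By Lemma~\ref{lem:layered}(iii), $f$ is an instance of \eqref{prob:icm}. When run on $f$, the algorithm outputs $x^*$ with probability at least $2/3$, and then it has made a query with $\Phi<1/2$. By Lemma~\ref{lem:layered}(ii), the runs on $f$ and on $h$ coincide up to the first such query. We accept with probability at least $2/3-o(1)$.

\smallskip\noindent\emph{Uniform case.} Fix $A$ and the random bits of $\A$. We reveal digit $t$ when a query passes layer $t-1$ for the first time. By Lemma~\ref{lem:layered}(i), every answer is determined by the revealed digits. Let $Z_t=0$ if the query that reveals digit $t$ also passes layer $t$. Let $Z_t=1$ otherwise, including when the digit is never revealed.

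When a query $x$ reveals digit $t$, the integer $\fl{8^j\beta_i}$ is uniform among eight consecutive values. At most four of them are at distance less than $2$ from $8^jY_i(x)$. Hence $Z_t=1$ with conditional probability at least $1/2$.

Suppose that we accept, and consider the first query that passes all layers. At this point every digit is revealed. There were at most $dk/12=L/4$ earlier queries, and each stopped at a single layer. Therefore $\sum_tZ_t\le L/4$. By Lemma~\ref{lem:coins}, this has probability at most $e^{-L/8}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:tradeoff} and \ref{thm:main}(a)]
For Theorem~\ref{thm:tradeoff}, use the integer encoding, with $k$ a sufficiently large constant multiple of $\kappa(3d)$. For Theorem~\ref{thm:main}(a), use the binary encoding. The number of calls is $O((d\log d)^{2-\delta})$, which is at most $dk/12$ for some $k=\tilde O(d^{1-\delta})$. The statement on lattice problems follows from Theorem~\ref{thm:regev}.
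\end{proof}

Functions with nested scales are the classical tool for oracle lower bounds, going back to Nemirovski and Yudin \cite{NY}. Their argument needs a minimizer with many bits of entropy, whereas ours has only $O(n\log(2R))$. Pseudorandomness takes the place of the missing entropy. In the opposite direction, Gamarnik and Zadik \cite{GZ} used basis reduction to recover an integer vector from few very precise linear measurements.

\section{The lower bound for evaluation oracles}\label{sec:eval}

We now replace the layers \eqref{eq:digit} by ones that cost nearly $d$ evaluations per bit of $\beta$. Each block of $d$ bits will be hidden in the sum of nearly $d$ Gaussian vectors.

\begin{theorem}\label{thm:eval}
There is a constant $c>0$ such that the following holds for either encoding. Suppose that an algorithm $\A$ solves \eqref{prob:icm} for minimizers of that form in time $T$, with at most $c\,d^2k/\log^2d$ evaluations. Then $\LWE(d,2^k)$ can be solved in time $\mathrm{poly}(d,T)$.
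\end{theorem}

Theorem~\ref{thm:main}(b) follows from the binary encoding with $k=\tilde O(d^{1-\delta})$. A nearly quadratic lower bound for approximate minimization from exact values, with no integrality promise, was obtained by Kerger \cite{Kerger}. We need a distributional bound that can be repeated over $k$ scales, and we prove it next.

\subsection{Estimating a sum from minimum queries}

\begin{lemma}\label{lem:sum}
Let $a_1,\dots,a_m\in\R^d$ be independent standard Gaussian vectors, $m\ge2$, and let $S=\sum_ta_t$. An algorithm adaptively chooses $Q$ vectors $w_1,\dots,w_Q$, and for each of them it learns $\min_ta_t^\T w_i$ exactly. It then outputs a vector $w$ with $\|w\|\le1$. Then $\E(S^\T w)^2\le8Q\ln m+m$.
\end{lemma}
\begin{proof}
We may assume that the algorithm is deterministic. Let $X=(a_1,\dots,a_m)\in\R^{md}$. For $\tau\in[m]^Q$, consider the run in which the $i$th query $w_i$ is answered by $a_{\tau_i}^\T w_i$. Let $V_\tau$ be the list of answers in this run, and let $\Pi_\tau$ be the orthogonal projection onto the span of the $Q$ measured linear functionals of $X$. By rotational invariance, each measurement that is linearly independent of the earlier ones reveals one fresh standard Gaussian coordinate. Hence $\|\Pi_\tau X\|^2$ is stochastically dominated by a $\chi^2$ variable with $Q$ degrees of freedom. Moreover, given $V_\tau$, the vector $X-\Pi_\tau X$ is a standard Gaussian in the kernel of $\Pi_\tau$.

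Let $\tau^*$ be the sequence of smallest minimizing indices in the true run. The \emph{view} $(\tau^*,V_{\tau^*})$ determines $w$. Given $V_\tau$, the event $\tau^*=\tau$ is described by linear inequalities, each involving a single vector $a_t$. Conditioned on the view, the vectors $a_t$ are therefore independent, and each has covariance at most $I$.

Let $\bar X$ and $\bar S$ be the conditional means given the view, and let $p_\tau=\Pr[\tau^*=\tau\mid V_\tau]$. The bound on conditional Gaussian means gives
\[
\|\bar X\|^2\le\|\Pi_{\tau^*}X\|^2+2\ln(1/p_{\tau^*}).
\]
Since $\E\exp(\|\Pi_\tau X\|^2/4)\le2^{Q/2}$ for each $\tau$, we have
\[
\E\max_\tau\|\Pi_\tau X\|^2\le4\ln(m^Q2^{Q/2})\le6Q\ln m .
\]
By the concavity of $p\ln(1/p)$,
\[
\E\ln(1/p_{\tau^*})=\sum_\tau\E[p_\tau\ln(1/p_\tau)]\le\sum_\tau\Pr[\tau^*=\tau]\ln\frac1{\Pr[\tau^*=\tau]}\le Q\ln m .
\]
Thus $\E\|\bar X\|^2\le8Q\ln m$.

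Conditional independence implies that the conditional covariance matrices of $S$ and $X$ have the same trace. As $\E\|S\|^2=md=\E\|X\|^2$, it follows that $\E\|\bar S\|^2=\E\|\bar X\|^2$. Finally, the conditional variance of $S^\T w$ is at most $m$, so $\E(S^\T w)^2\le\E\|\bar S\|^2+m$.
\end{proof}

\subsection{The construction}

For $j\in[k]$, let $\sigma_j\in\{-1,1\}^d$ have entry $+1$ at those $i$ for which the $j$th binary digit of $\beta_i$ is $1$. For $j\in[k+1]$, define
\[
w_j(x):=2\left(2^{j-1}Y(x)-\fl{2^{j-1}\beta}\right)-\mathbf 1 ,
\]
and let $w_j^*\in[-1,1)^d$ be the same expression with $\beta$ in place of $Y(x)$. Then
\begin{equation}\label{eq:shift}
w_{j+1}(x)=2w_j(x)-\sigma_j,\qquad w_j^*=\tfrac12(\sigma_j+w^*_{j+1}).
\end{equation}
Let $m:=\fl{c_0d/\ln d}$ for a small constant $c_0>0$. For each $j\in[k]$, sample standard Gaussian vectors $a_{j1},\dots,a_{jm}\in\R^d$. In each coordinate, negate all $m$ entries if necessary, so that $S_j:=\sum_ta_{jt}$ has sign pattern $\sigma_j$. In the uniform case, the resulting $km$ vectors are again independent standard Gaussians. Define
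\[
G_j(x):=\frac{\|w_j(x)\|_\infty-1}2,\qquad F_j(x):=2-\frac{8\sqrt m}d\min_{t\in[m]}a_{jt}^\T w_j(x).
\]
These functions are convex. The layers are $\varphi_0,G_1,F_1,\dots,G_k,F_k$, in this order, and we set $\Lambda=d$. We call the sample \emph{regular} if
\[
\|a_{jt}\|_1\le d\quad\text{and}\quad a_{jt}^\T w_j^*\ge\frac d{4\sqrt m}\qquad\forall j\in[k],\ t\in[m].
\]
It is \emph{strongly regular} if this holds with $0.9d$ and $0.3d/\sqrt m$ on the right-hand sides.

\begin{lemma}\label{lem:regular}
For a regular sample, the sequence is $d$-layered, and $\Phi(x^*)\le0$ in the planted case. In the uniform case, the sample is strongly regular with probability $1-o(1)$.
\end{lemma}
\begin{proof}
We have $G_1\le\varphi_0+1$, and \eqref{eq:shift} gives $G_{j+1}\le2G_j+1$. Regularity gives
\[
F_j\le2+8\sqrt m\,(2G_j+1)\le26\sqrt m\max\{1,G_j\},
\]
and $26\sqrt m\le d$. In the planted case $w_j(x^*)=w_j^*$, so $G_j(x^*)\le0$ and $F_j(x^*)\le0$.

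In the uniform case, $a_{jt}^\T w_j^*$ is a sum of $d$ independent terms, each bounded by the absolute value of a standard Gaussian. The vector $w^*_{j+1}$ is independent of $a_{jt}$. By \eqref{eq:shift} and the symmetry in $t$,
\[
\E\,a_{jt}^\T w_j^*=\frac{\E\,S_j^\T\sigma_j}{2m}=\frac{\E\|S_j\|_1}{2m}=\frac d{\sqrt{2\pi m}}>\frac{0.39\,d}{\sqrt m}.
\]
By sub-Gaussian concentration, the sum falls below $0.3d/\sqrt m$ with probability $e^{-\Omega(d/m)}$. This is at most $d^{-3}$ if $c_0$ is small enough. Similarly, $\|a_{jt}\|_1$ has mean below $0.8d$ and exceeds $0.9d$ with probability $e^{-\Omega(d)}$. A union bound over the $km\le d^2$ vectors completes the proof.
\end{proof}

\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:eval}]
Given $(A,b)$, we sample the vectors $a_{jt}$. We accept immediately if the sample is not regular, and continue if it is strongly regular; in between, either action is allowed. We then run $\A$ within its resource bounds, and answer each new query $(x,p)$ by
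\[
2^{-p}\fl{2^ph(x)+U},
\]
with an independent uniform $U\in[0,1)$. The output counts as one last query. We accept if some query has $\Phi<1/2$, and reject if all queries have $\Phi\ge1$. Again, either action is allowed in between.

\smallskip\noindent\emph{Running time.} The margins in the two tests allow us to perform them in finite precision. Queries have encoding length at most $T$, and $p\le T$. Sampling $\mathrm{poly}(d,T)$ bits of each Gaussian thus determines $h(x)$ within $2^{-2T-d}$, except with negligible probability. Such an error changes an answer with probability $O(2^{-T-d})$. The procedure can therefore be implemented in time $\mathrm{poly}(d,T)$, up to statistical distance $o(1)$.

\smallskip\noindent\emph{Planted case.} Unless we accept immediately, the sample is regular. Lemmas~\ref{lem:layered} and~\ref{lem:regular} then apply exactly as in the proof of Theorem~\ref{thm:first}, and we accept with probability at least $2/3-o(1)$.

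\smallskip\noindent\emph{Uniform case.} Modify the oracle so that, for a point stopping at layer $\tau$, it uses $\max_{t\le\tau}\omega^t\varphi_t(x)$ in place of $h(x)$. By Lemmas~\ref{lem:layered}(i) and~\ref{lem:regular}, with probability $1-o(1)$ we do not accept immediately and this changes no answer. It suffices to show that, with the modified oracle and an unconditioned sample, a query passes all layers with probability $o(1)$.

Let $Q_0:=\fl{dm/(10^4\ln m)}$. A query \emph{reaches stage $j$} if it passes the layer $G_j$. Stage $j$ is \emph{fast} if one of the first $Q_0$ queries that reach it passes $F_j$, and \emph{slow} otherwise. Condition on $A$, on the randomness of $\A$ and of the rounding, and on the vectors of stages $1,\dots,j-1$. This determines which of these stages are fast, and it determines the map $w_j(\cdot)$. The vectors $a_{jt}$ remain independent standard Gaussians. Until a query passes $F_j$, the answers depend on the remaining randomness only through the values $\min_ta_{jt}^\T w_j(x)$ at the queries that reach stage $j$.

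If $x$ passes $F_j$, then $w=w_j(x)$ satisfies $\|w\|_\infty<3$, and $a_{jt}^\T w>d/(8\sqrt m)$ for all $t$. Summing over $t$ gives
\[
\frac{S_j^\T w}{\|w\|}>\frac{d\sqrt m/8}{3\sqrt d}=\frac{\sqrt{dm}}{24}.
\]
Apply Lemma~\ref{lem:sum} to the procedure that outputs $w/\|w\|$ for the first such query if the stage is fast, and $0$ otherwise. By Markov's inequality, stage $j$ is fast with conditional probability at most
\[
\frac{576\,(8Q_0\ln m+m)}{dm}\le\frac12 .
\]
By Lemma~\ref{lem:coins}, more than $k/4$ stages are slow with probability at least $1-e^{-k/8}=1-o(1)$. If some query passes all layers, then for each slow stage $j$, at least $Q_0$ earlier queries have stopped at $F_j$. This takes more than $kQ_0/4=\Omega(d^2k/\log^2d)$ evaluations, which exceeds the budget of $\A$ when $c$ is small.
\end{proof}

\section{An algorithm for small coefficients}\label{sec:alg}

We now prove Theorem~\ref{thm:alg}. Let $x^*$ be the lexicographically smallest minimizer of $f$ over $P$. It is a vertex of the set of minimizers, and hence integral. We maintain an affine subspace $W$ and a polytope $K\subseteq W$ containing $x^*$. Let $\Pi$ be the orthogonal projection onto the linear space parallel to $W$. A vector $a$ is \emph{active} if $\Pi a\ne0$.

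The polytope $K$ is defined by two kinds of inequalities. \emph{Integer cuts} are the facets of $B$ and the inequalities returned by the separation oracle. \emph{Deep cuts} come from subgradients, and $x^*$ will be far from their boundaries. As a result, $K$ can only become thin because of an integer cut, and then we learn an equation satisfied by $x^*$. We use the parameters
\[
\lambda:=\frac1{200n},\qquad\eta:=\frac\lambda{24N^2},\qquad\rho:=\frac\eta{2n\Delta},\qquad\varepsilon:=\frac\rho{8nR},\qquad r:=\frac\rho{4\sqrt n\,(n+1)} .
\]

\subsection{The basic scheme}

Start with $W=\R^n$, $K=B$, and $\mathcal N=\D$, and repeat the following steps.
\begin{enumerate}
\item While some active $a\in\mathcal N$ has $\wid_a(K)<1$, let $\ell$ be the unique integer value of $a^\T x$ on $K$, and intersect $W$ and $K$ with $\{x:a^\T x=\ell\}$. If $W$ is a single point, return it.
\item Compute the center $z_0$ of a $0.99$-maximal ellipsoid $E\subseteq K$. Find $z\in(1-\lambda)z_0+\lambda K$ such that $\mathrm{dist}(a^\T z,\Z)\ge\eta$ for every active $a\in\D$.
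\item Obtain a subgradient $g$ at $z$. If $\Pi g=0$, replace $g$ by the first active unit vector. Let $\hat g:=\Pi g/\|\Pi g\|_\infty$. Obtain $u$ by rounding the entries of $\hat g$ towards zero to multiples of $\varepsilon$.
\item Call the separation oracle at $y:=z-\rho\,\Pi u$. If it returns $a^\T x\le b$, add $a$ to $\mathcal N$ and add the integer cut $a^\T x\le\fl b$ to $K$. If $y\in P$, add the deep cut $u^\T x\le\theta$, where $\theta$ is $u^\T z$ rounded down to a multiple of $\rho/4$.
\end{enumerate}

\subsection{Analysis}

Since $\|\Pi u\|\le\sqrt n$, every $a$ with $\|a\|_\infty\le\Delta$ satisfies
\begin{equation}\label{eq:close}
|a^\T(y-z)|\le n\Delta\rho=\eta/2 .
\end{equation}

\begin{lemma}\label{lem:deep}
We always have $x^*\in K$, and every deep cut satisfies $u^\T x^*\le\theta-\rho/4$.
\end{lemma}
\begin{proof}
Step~1 and the integer cuts keep $x^*$, because it is an integral point of $P$. Suppose that $y\in P$. By \eqref{eq:close} and the choice of $z$, the segment $[y,2z-y]$ lies in a single cell; it lies in $B$ because $\D$ contains the unit vectors. Thus $f$ is affine on this segment, and the subgradient $g$ at its midpoint satisfies $f(y)=f(z)+g^\T(y-z)$. Consequently,
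\[
f(y)\ge f(x^*)\ge f(z)+g^\T(x^*-z)=f(y)+g^\T(x^*-y).
\]
If $\Pi g\ne0$, this gives $\hat g^\T(x^*-y)\le0$. If $\Pi g=0$, it shows that $y$ is a minimizer. All coordinates before the first active one are constant on $W$, so the choice of $x^*$ again gives $\hat g^\T(x^*-y)\le0$.

It follows that $u^\T(x^*-y)\le\varepsilon\|x^*-y\|_1\le\rho/4$. Moreover, $\|\Pi u\|\ge\|\hat g\|-\sqrt n\,\varepsilon\ge1-\sqrt n\,\varepsilon$, so $u^\T(z-y)=\rho\|\Pi u\|^2\ge3\rho/4$. Hence $u^\T x^*\le u^\T z-\rho/2\le\theta-\rho/4$.
\end{proof}

\begin{lemma}\label{lem:ball}
At the start of Step~2, $K$ contains a ball of radius $r$ in $W$.
\end{lemma}
\begin{proof}
For each inequality of $K$ with an active normal, let $d_i(x)$ be the signed distance within $W$ from $x$ to its boundary. The inradius of $K$ is $r^*=\max_{x\in W}\min_id_i(x)$. A basic optimal solution of the dual linear program gives weights $\nu_i\ge0$ that sum to $1$, at most $n+1$ of them nonzero, such that $\sum_i\nu_id_i(x)=r^*$ for all $x\in W$. For the index $i$ of largest weight, $0\le d_i(x)\le(n+1)r^*$ on $K$.

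If this inequality is a deep cut, then $d_i(x^*)\ge\rho/(4\sqrt n)$ by Lemma~\ref{lem:deep}. If it is an integer cut, then $K$ has width at least $1$ along its normal, so some $x\in K$ has $d_i(x)\ge1/(\sqrt n\Delta)\ge\rho/(4\sqrt n)$. In both cases $r^*\ge r$.
\end{proof}

\begin{lemma}\label{lem:sample}
The point $z$ in Step~2 can be found in expected polynomial time.
\end{lemma}
\begin{proof}
For each active $a\in\D$, compute $p_a,p_a'\in K$ with $a^\T(p_a-p'_a)\ge1$. Choose a uniform point on each segment $[p_a,p_a']$, independently. Let $p$ be the average of these points, and let $z=(1-\lambda)z_0+\lambda p$. Given the other choices, $a^\T z$ is uniform on an interval of length at least $\lambda/N$. It is thus within $2\eta$ of an integer with probability at most $12\eta N/\lambda=1/(2N)$. With probability at least $1/2$, this happens for no active $a\in\D$. Truncating the random choices to polynomially many bits changes each $a^\T z$ by less than $\eta$. We test the required condition, and repeat if it fails.
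\end{proof}

\begin{lemma}\label{lem:progress}
Either Step~4 multiplies $\mu(K)$ by at most $0.9$, or the following Step~1 decreases the dimension of $W$.
\end{lemma}
\begin{proof}
Write $z=(1-\lambda)z_0+\lambda p$ with $p\in K$. The ellipsoid $E_1=(1-\lambda)E+\lambda p$ lies in $K$ and has center $z$. Note that $0.99(1-\lambda)^{2n}\ge0.98$ and $0.845/0.98^2<0.9$. A deep cut implies $u^\T x\le u^\T z$, so in that case the claim follows by applying Theorem~\ref{thm:ellipsoid}(i) to $E_1$.

Now consider an integer cut. Its normal $a$ is active, since $a^\T x^*\le b<a^\T y$. If $\wid_a(K)<1$, then the following Step~1 decreases the dimension. Otherwise, Theorem~\ref{thm:ellipsoid}(ii) provides $p'\in E_1$ with $a^\T(p'-z)\ge(1-\lambda)/(4n)\ge1/(5n)$. The ellipsoid $E_2=(1-\lambda)E_1+\lambda p'$ is $0.98$-maximal. By \eqref{eq:close}, its center $z'$ satisfies
\[
a^\T z'\ge a^\T z+\frac\lambda{5n}\ge a^\T z+\frac\eta2\ge a^\T y>b .
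\]
We apply Theorem~\ref{thm:ellipsoid}(i) to $E_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By Lemma~\ref{lem:deep}, the returned point is $x^*$. Let $K\subseteq W$ and $K'\subseteq W'$ be the polytopes at two consecutive executions of Step~2, and let $j=\dim W-\dim W'$. If $j=0$, then $\mu(K')\le0.9\mu(K)$ by Lemma~\ref{lem:progress}.

Suppose that $j\ge1$, and let $\alpha=1/(n+1)$. Let $E'$ be the largest ellipsoid in $K'$, and let $C\subseteq K$ be the ball from Lemma~\ref{lem:ball}. The set $(1-\alpha)E'+\alpha C$ lies in $K$. It contains an ellipsoid whose semi-axes are those of $(1-\alpha)E'$, together with $j$ semi-axes of length $\alpha r$ orthogonal to $W'$. As $(1-\alpha)^n\ge1/e$, we obtain
\[
\mu(K')\le\left(\frac{e(n+1)}r\right)^j\mu(K).
\]
The values of $j$ sum to at most $n$. At the first execution of Step~2 we have $\mu(K)\le R^n$, and at every execution we have $\mu(K)\ge r^n$. The number of iterations is therefore $O(n\log(nR/r))=O(n\log(nNR\Delta))$, with two oracle calls in each.

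The oracle answers are used only to compute $\hat g$, $u$, and $\fl b$. The roundings can be done by binary search, noting that $|b|\le nR\Delta$. All coefficients in the descriptions of $W$ and $K$ have $O(\log(nNR\Delta))$ bits. Hence all other computations take expected time $\mathrm{poly}(N,\log(R\Delta))$.
\end{proof}

\paragraph{Applications}
A linear function is $\D$-linear when $\D$ consists of the unit vectors. This gives the bound for $0/1$ polytopes stated in the introduction.

Next, let $\D$ consist of the vectors $e_i$ and $e_i\pm e_j$. The standard convex extensions of $L^\natural$-convex functions on integer boxes \cite{Murota} and of bisubmodular functions \cite{Qi} are $\D$-linear. Their minimizers form integral polytopes, and a subgradient costs $n+1$ evaluations. These two classes can therefore be minimized with $O(n^2\log(nR))$ and $O(n^2\log n)$ evaluations, respectively, independently of the function values.

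\paragraph{Comparison to earlier algorithms}
The idea of keeping the localization set when the dimension drops, and amortizing the change in its volume, is due to Jiang \cite{Jiang}. He finds a thin integer direction by basis reduction. Lemma~\ref{lem:ball} shows that under our assumptions such a direction is already in an explicit list. For submodular functions, a nearly quadratic number of evaluations was obtained by Ene and Nguyen \cite{EN} with a better arithmetic bound, and we claim no improvement in that case. Dadush, V\'egh, and Zambelli \cite{DVZ22} solve linear programs exactly with $O(n^2\log(n/\delta))$ separation calls, where $\delta$ is a condition number of the constraints. Their result does not require integrality and also produces dual solutions.

\section{Variants for separation oracles}\label{sec:variants}

Theorem~\ref{thm:alg} relies on small normals and on integrality. We show that each of these matters, even when $f=0$ and $P$ is a single point.

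\subsection{Large coefficients}\label{sec:tight}

\begin{theorem}
Let $d$ and $k$ be as in Section~\ref{sec:first}, and let $n=3d$, $R=n^2$, and $\Delta=2^k$. Suppose that a polynomial-time algorithm finds a point in every nonempty integral polytope $P\subseteq[-R,R]^n$, using at most $(n\log_2\Delta)/36$ calls to a separation oracle with normals in $\{-\Delta,\dots,\Delta\}^n$. Then $\LWE(d,\Delta)$ can be solved in polynomial time.
\end{theorem}
\begin{proof}
Use the integer encoding and the layers \eqref{eq:digit}, and let $P=\{x^*\}$. If $\Phi(x)\ge1/2$, the first maximizing affine piece of $h$ is positive at $x$ and nonpositive at $x^*$. The oracle returns the inequality stating that this piece is nonpositive. After scaling, its normal is, up to sign, a unit vector or a row of $(A\mid I\mid-qI)$. If $\Phi(x)<1/2$ and $x\ne x^*$, the oracle separates $x$ by a coordinate inequality. The proof of Theorem~\ref{thm:first} now applies unchanged.
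\end{proof}

Thus, for $R=n^2$ and $n\le\Delta\le2^{n^{1-\delta}}$, the oracle complexity of linear optimization over integral polytopes in polynomial time is $\Theta(n\log\Delta)$, provided that LWE is hard for moduli of order $\Delta$. In exponential time, $O(n\log n)$ calls suffice for every $\Delta$ \cite{Jiang}.

\subsection{Non-integral solutions}

Without integrality, quadratically many calls are needed unconditionally, even for a totally unimodular system. Let $\gamma_j=(2n)^{-j}$. For a permutation $\pi$ of $[n]$, define the point $x^\pi$ by $x^\pi_{\pi(j)}=\gamma_j$.

\begin{proposition}
There are separation oracles for the sets $\{x^\pi\}$, returning only the inequalities $\sum_ix_i\ge\sum_{j=1}^n\gamma_j$ and $x_i\le\gamma_j$, such that any algorithm that always finds $x^\pi$ makes at least $n(n-1)/4$ calls in expectation for a uniformly random $\pi$.
\end{proposition}
\begin{proof}
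If $x$ violates the sum inequality, the oracle returns it. Otherwise, it proceeds through $j=1,\dots,n$. Let $i$ be the first index of a largest coordinate of $x$ outside $\{\pi(1),\dots,\pi(j-1)\}$; we regard $i$ as a guess for $\pi(j)$. If the guess is wrong, the oracle returns $x_i\le\gamma_{j+1}$. If it is right and $x_i>\gamma_j$, the oracle returns $x_i\le\gamma_j$. Otherwise it continues with $j+1$.

On reaching $j$, we have $x_{\pi(\ell)}\le\gamma_\ell$ for all $\ell<j$. The sum inequality then gives $x_i\ge\gamma_j/n>\gamma_{j+1}$, so the returned inequality is violated. If the loop finishes, then $x=x^\pi$, and all guesses were right.

Each call contains at most one wrong guess. Given $\pi(1),\dots,\pi(j-1)$, the index $\pi(j)$ is uniform among $n-j+1$ values. Until it is guessed, the answers only exclude the wrong guesses for it. The expected number of these is at least $(n-j)/2$, and we sum over $j$.
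\end{proof}

\end{document}
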